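\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\hi}{\theta^{\rm hi}}
\newcommand{\lo}{\theta^{\rm lo}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Tight Space Bounds for Distances and Spectral Sparsifiers\\ in Dynamic Graph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
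\maketitle

\begin{abstract}
When the edges of a graph are only inserted, one pass and near-linear space suffice to approximate its cuts, its spectrum and its distances. When edges can also be deleted, cuts remain easy, but the known algorithms for distances and for weighted spectral sparsification need polynomially more space. We show that this loss is necessary, and we determine it up to polylogarithmic factors.

For every stretch $D\le n^{2/3}$, approximating distances in one pass over a strict turnstile stream whose final graph is simple takes $\tilde\Theta(n^2/D^{3/2})$ bits. If the final graph may have parallel edges, the answer is $\tilde\Theta(n^2/D)$ for every $D\le n$, so no semi-streaming algorithm does much better than a spanning forest. Spectral sparsification of weighted graphs needs $\tOm(n^{6/5})$ bits. The lower bounds hold for arbitrary randomized algorithms on streams of polynomial length. All three come from one theorem on linear sketches over finite abelian groups, which we prove using the geometry of numbers.
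\end{abstract}

\section{Introduction}

A semi-streaming algorithm reads the edges of an $n$-vertex graph in adversarial order and keeps $\tO(n)$ bits. Two of the first things shown to be possible in this model were spanners, which approximate all distances \cite{FKMSZ}, and sparsifiers, which approximate all cuts. The latter is due to Ahn and Guha \cite{AG}, who used $\tO(n/\epsilon^2)$ space and conjectured that this is tight, as it turned out to be \cite{ACK}. Their broader aim was to open up a richer class of graph problems to one-pass algorithms.

Much of that program has been carried out even for \emph{dynamic} streams, in which edges are deleted as well as inserted. Linear sketches of near-linear size give spanning forests \cite{AGM1}, cut sparsifiers \cite{AGM2}, and spectral sparsifiers of unweighted graphs \cite{KLMMS}. Cut sparsifiers can also be maintained when updates change the edge weights \cite{CKL,LMW}.

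Two basic tasks have resisted. The first is distances. Filtser, Kapralov and Nouri \cite{FKN} obtain stretch $D$ in $\tO(n+n^2/D^{3/2})$ space. They suggested that this tradeoff is close to optimal, and formally conjectured so for linear sketches of near-linear size. The published evidence concerns special sketches: random Gaussian projections \cite{AKY}, and, for part of the tradeoff and graphs with real weights, sketches in which each measurement looks at one vertex \cite{CKL}. The second task is spectral sparsification of weighted graphs, for which Chen, Khanna and Li \cite{CKL} use $\tO(n^{6/5})$ measurements. Chen, Chen and Yang \cite{CCY} recently proved that this many real linear measurements are needed. They left open whether a space bound for streaming algorithms follows.

\paragraph{Our Results:} We prove the following for all one-pass randomized algorithms on dynamic streams of polynomial length.
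\begin{enumerate}
\item If the final graph is simple, a $D$-approximation of a single distance needs $\tOm(n^2/D^{3/2})$ bits. Thus the entire tradeoff of \cite{FKN} is optimal up to polylogarithmic factors. Their conjecture is the special case at one end of the curve.
\item If the final graph may have multiplicities up to $\sqrt D$, the bound rises to $\tOm(n^2/D)$, which is again tight. In semi-streaming space the best stretch for multigraphs is $n/\mathrm{polylog}(n)$.
\item A $\kappa$-approximate spectral sparsifier of a weighted graph, or even a $\kappa$-approximation of one effective resistance, needs $\tOm(n^{6/5}/\kappa^{2/5})$ bits. For constant $\kappa$ this matches \cite{CKL}. A semi-streaming algorithm must have $\kappa=\tOm(\sqrt n)$, although it can preserve all cuts within $1\pm\epsilon$.
\end{enumerate}
Our hard streams have parallel edges at intermediate times. For linear sketches, over any finite abelian group, no stream is involved, and the first bound holds even if the sketch works only on simple graphs.

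\section{Background and Notation}

Throughout, $n$ is large, $\log$ has base two, and $\tO,\tOm$ hide factors $(\log n)^{O(1)}$. Let $E$ be the set of pairs of vertices. A graph is a vector $x\in\Z_{\ge0}^E$. Distances count edges in the support of $x$; in spectral questions $x_f$ is the weight of $f$. A \emph{dynamic stream} is a sequence of at most $n^{40}$ updates $x_f\leftarrow x_f\pm1$ that starts at $0$ and keeps $x\ge0$. An algorithm may be non-uniform and has free access to a random string. Its space is the number of bits kept between updates, which we take to include a count of the updates. The query pair is revealed after the stream. A $D$-approximation of $d$ is a number in $[d,Dd]$.

We write $\one_f$ for a unit coordinate vector, $|\theta|_J$ for the Euclidean norm of $\theta$ on the coordinates $J$, and $\TV$ for total variation distance.

\begin{definition}
A \textbf{sketch of size $s$} is a homomorphism $a:\Z^E\to\G$ into an abelian group of order at most $2^s$. We put $a_f=a(\one_f)$. For $J\subseteq E$, the \textbf{relation lattice} is $\Lambda(J)=\{z\in\Z^J:a(z)=0\}$.
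\end{definition}

This covers measurements over finite fields, and also integer measurements, which can be reduced modulo a number exceeding their range. Our lattices need not have full rank. Determinants and duals are taken within the span, and $\det\{0\}=1$.

\begin{definition}
A lattice $R$ is \textbf{$\lambda$-fine} if $\det R\le\lambda^{\rk R-\rk R'}\det R'$ for every sublattice $R'$. Equivalently, every sublattice $S$ of the dual $R^*$ has $\det S\ge\lambda^{-\rk S}$.
\end{definition}

The equivalence is the identity $\det(R^*\cap R'^\perp)=\det R'/\det R$ for primitive $R'$. The notion comes from the theory of stable lattices \cite{Grayson}. We use it through the reverse Minkowski theorem.

\begin{theorem}\label{thm:rm}\cite{RS}
If every sublattice of a lattice $S$ of rank $d$ has determinant at least $1$, then $\sum_{\theta\in S\setminus\{0\}}\exp(-\pi b^2|\theta|^2)\le1/2$ for $b=10(\ln d+2)$.
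\end{theorem}

We also need two known probabilistic facts.

\begin{lemma}\label{lem:sample}
Let $Q_j\succeq0$ be matrices of dimension at most $n^2$ with $\|Q_j\|\le\delta$ and $\sum_jQ_j\preceq I$. Split the indices into groups. From each group independently choose a uniform subset of a prescribed size, at most a $p$ fraction of the group. With probability at least $1-n^{-20}$,
\[
\sum_{j\text{ chosen}}Q_j\preceq p\sum_jQ_j+\gamma I,\qquad\gamma=10\sqrt{\delta\ln n}.
\]
\end{lemma}

\begin{proof}
Assume $\gamma\le1$, and let $S$ be the chosen sum. For sampling with replacement, the matrix Bernstein bound \cite{Tropp} gives $\E\tr e^{u(S-\E S)}\le n^2e^{u^2\delta}$ for $0\le u\le1/\delta$. As $\tr\exp$ is convex, Hoeffding's comparison \cite{Hoeffding,GN}, applied to each group, gives the same bound without replacement. Take $u=\gamma/(2\delta)$ and use Markov's inequality.
\end{proof}

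\begin{lemma}\label{lem:perm}\cite{BCLM}
Let $\pi$ be a uniform bijection between two finite sets. If functions $F_i(\pi)\in[0,1]$ depend on the restrictions of $\pi$ to disjoint sets, then $\E\prod_iF_i\le\prod_i(\E F_i)^{1/2}$.
\end{lemma}

\begin{proof}
We may assume $F_i>0$. Evolve each $F_i$ under the random transposition semigroup, with generator $\mathcal L$. This preserves the set on which $F_i$ depends. Let $F=\prod_i\sqrt{F_i}$. A transposition changes at most two factors, so $\sqrt{xy}\le(x+y)/2$ gives $\mathcal LF\le F\sum_i\mathcal LF_i/(2F_i)$, which is the time derivative of $F$. Since $\E\mathcal LF=0$, the mean $\E F$ increases to its limit $\prod_i(\E F_i)^{1/2}$. Finally $\prod_iF_i\le F$ at time zero.
\end{proof}

\section{A Hard Distribution}\label{sec:hard}

We describe a fixed graph $H$ on $n$ \emph{slots}. A uniform bijection $\pi$ then places the slots on the vertices. We identify a pair of slots with its image, so $a_f$ and $\Lambda(J)$ depend on $\pi$ when $f$ and $J$ are given by slots.

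A \emph{ring of type $(b,c,\ell)$} has disjoint layers $X_1,Y_1,\dots,X_\ell,Y_\ell$ in cyclic order, with $|X_i|=b$ and $|Y_i|=c$. Consecutive layers are completely joined, so $X_i$ is joined to $Y_{i-1}$ and $Y_i$. Slots in the $X_i$ are \emph{rows} and slots in the $Y_i$ are \emph{columns}.

The parameters are powers of two $r,t,q$ with $t\le q$ and $q\ge2$. Let $T=\lceil40\log n\rceil$, and let $n_0$ be the largest power of two not above $n/(4T\log n)$. Let $w_0$ be the smallest power of two not below $C_0r\log^3n$. Here and below $C_0,C_1,C_2$ are large absolute constants. Put
\begin{equation}\label{eq:fit}
w=tw_0,\qquad\ell=2q^2,\qquad\text{and assume}\quad w\ell\le n_0 .
\end{equation}
Let $F_\rho$ be the union of $n_0/\rho$ disjoint copies of the biclique $K_{\rho,\rho}$. The \emph{background} $B$ consists of $T$ disjoint copies of $F_\rho$ for each power of two $\rho\in[r,n_0]$. The graph $H$ is the disjoint union of $B$ and a ring of type $(w,w,\ell)$. The remaining slots are isolated.

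We put two kinds of noise on $H$. Let
\[
K=(q/t)\log^{C_1}n,\qquad\sigma=K\log^2n,\qquad U=\lceil\sigma\log n\rceil .
\]
The vector $\zeta\in\Z^H$ has independent coordinates in $[-U,U]$, with $\Prob[\zeta_f=j]$ proportional to $e^{-\pi j^2/\sigma^2}$. The vector $\omega$ is uniform in $\{0,1\}^H$. The next two theorems say that this noise hides a long edge from every small sketch.

\begin{theorem}\label{thm:gauss}
There is a pair $e$ of ring slots, depending only on the parameters, whose layers are at distance at least $q^2$ around the ring, and for which the following holds. For every sketch $a$ of size $s$, with probability at least $1-O\big(\frac{s\log^3n}{nr}\big)-n^{-5}$ over $\pi$,
\[
\TV\big(a(\zeta),\,a(\zeta)+a_e\big)=O(1/\log n).
\]
\end{theorem}

\begin{theorem}\label{thm:bits}
Suppose also that $t=q$, $s\ge n$ and $r\ge(s/n)\log^{C_2}n$. Then for every sketch $a$ of size $s$ we have $\E_\pi\TV\big(a(\omega),\,a(\omega)+a_e\big)=o(1)$.
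\end{theorem}

It helps to recall the earlier proofs. A layered graph with a long edge is the candidate instance of \cite{FKN}, and rings are used in \cite{CKL,CCY}. For real measurements it is enough to write the column of $e$ as a short real combination of the noisy columns. Chen, Chen and Yang \cite{CCY} do so by moving a star from block to block, using leverage scores, and they add a separate dense component to handle arbitrary measurements. Our background and our step-by-step motion play the same roles.

A real combination is of no use when the sketch takes values in a finite group and the noise consists of bits. We need an integer combination, and we need the integer relations to be dense enough for the noise to treat them as a continuum. Fineness measures this density. It passes from one set of edges to another through maps of small \emph{operator} norm, so we must simulate whole graphs and not only the edge $e$. We show that a ring simulates a much shorter ring, losing only a constant factor against what electrical resistance predicts. After $O(\log\log n)$ such rounds the ring contains $e$, and Theorem~\ref{thm:rm} yields Theorem~\ref{thm:gauss}. A separate exchange argument then replaces Gaussian noise by bits.

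\section{Proof of Theorem \ref{thm:gauss}}

\subsection{Single Edge}

\begin{definition}
A pair $f\in J$ is \textbf{$\tau$-redundant} in $J$ if some $2$-fine lattice $R\subseteq\Lambda(J)$ contains a vector $z$ with $z_f=1$ and satisfies $\dist(\one_f,\spn R)^2\le\tau$.
\end{definition}

Redundancy persists when $J$ grows. To find redundant pairs we use the potential
\[
\Phi(J)=\min_{R\subseteq\Lambda(J)}\big(\ln\det R+(|J|-\rk R)\ln2\big).
\]
The squared determinant of an integer lattice is a positive integer, so the minimum exists and $\Phi\ge0$. Taking $R=\Lambda(J)$ shows $\Phi(J)\le s$.

\begin{lemma}\label{lem:phi}
For $f\in J$ we have $\Phi(J)\ge\Phi(J-f)$, with equality if $a_f=0$. If $\Phi(J)-\Phi(J-f)\le\tau/2$ and $\tau\le1$, then $f$ is $\tau$-redundant in $J$.
\end{lemma}

\begin{proof}
Let $R$ attain $\Phi(J)$. By minimality it is $2$-fine. If $z_f=0$ throughout $R$, then $\Phi(J)-\Phi(J-f)\ge\ln2$. Otherwise the values $z_f$ form a group $c\Z$ with $c\ge1$. Put $R'=\{z\in R:z_f=0\}$ and $d=\dist(\one_f,\spn R)$. The projection of $\one_f$ on $\spn R$ is normal to $R'$ and has length $\sqrt{1-d^2}$, so
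\begin{equation}\label{eq:det}
\det R=\frac{c}{\sqrt{1-d^2}}\det R'.
\end{equation}
Hence $\Phi(J)-\Phi(J-f)\ge\ln c+d^2/2$. A difference of at most $\tau/2<\ln2$ thus forces $c=1$ and $d^2\le\tau$. If $a_f=0$, adding $\Z\one_f$ to a minimizer for $J-f$ shows $\Phi(J)\le\Phi(J-f)$.
\end{proof}

A sketch may simply store some edges, and these are never redundant. We remove such exceptions before $\pi$ is drawn. To \emph{erase} a pair $f\in E$ is to replace $a_f$ by $0$.

\begin{lemma}\label{lem:local}
One can erase an $O\big(\frac{s\log^3n}{nr}\big)$ fraction of $E$ so that the new sketch has the following property. Let $1/\tau\ge1$ be a power of two, and let $Q$ be a biclique on ring slots with both sides of size at least $Tr/\tau$. Then each edge of $Q$ is $\tau$-redundant in $Q\cup B$ with probability at least $1-n^{-20}$.
\end{lemma}

\begin{proof}
For a power of two $\rho\in[r,n_0]$, let $F$ be a uniformly placed copy of $F_\rho$ and let $\Psi_\rho=\E\Phi(F)\in[0,s]$. As long as some $f\in E$ and $\rho$ satisfy
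\[
\E[\Phi(F)-\Phi(F-f)\mid f\in F]>\frac r{4\rho},
\]
erase $f$. By Lemma~\ref{lem:phi} this turns $\Phi(J)$ into $\Phi(J-f)$ for every $J\ni f$. So no $\Psi_{\rho'}$ increases, and $\Psi_\rho$ drops by at least $\frac{n_0\rho}{|E|}\cdot\frac r{4\rho}$. At most $4s|E|\log n/(n_0r)$ pairs are erased, as claimed.

Now let $\rho=r/\tau$, fix an edge $g$ of $Q$, and condition on the images of its ends. The graph $Q\cup B$ contains $T$ copies of $F_\rho$ through $g$ that share only these two slots: take one biclique of each copy from $Q$ and the others from $B$. All oriented edges of $F_\rho$ are equivalent under its automorphisms. So by Markov's inequality and Lemma~\ref{lem:phi}, $g$ is $\tau$-redundant in a given copy with probability at least $1/2$. By Lemma~\ref{lem:perm}, all $T$ copies fail with probability at most $2^{-T/2}\le n^{-20}$.
\end{proof}

Until the last paragraph of this section, $a$ is the sketch after erasure.

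\subsection{Routes}

\begin{lemma}\label{lem:fine}
\begin{enumerate}
\item[(a)] If a linear map of norm at most $c$ takes a $\lambda$-fine lattice $R$ onto a lattice $R_1$, then $R_1$ is $c\lambda$-fine.
\item[(b)] If $R'\subseteq R$ is $\lambda$-fine, and so is the projection of $R$ orthogonal to $R'$, then $R$ is $\lambda$-fine.
\item[(c)] $\Lambda(J)$ has a largest $\lambda$-fine sublattice, which we denote by $R_\lambda(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The adjoint map embeds $R_1^*$ in $R^*$, and multiplies the determinant of a sublattice $S$ by at most $c^{\rk S}$.

(b) Let $S\subseteq R^*$. Then $S\cap R'^\perp$ lies in the dual of the projection of $R$, and the projection of $S$ on $\spn R'$ lies in $R'^*$. The ranks of these two lattices add up to $\rk S$, and their determinants multiply to $\det S$.

(c) By (a) and (b), a sum of two $\lambda$-fine sublattices of $\Lambda(J)$ is $\lambda$-fine. Ascending chains of sublattices are finite.
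\end{proof}

Let $P$ be the orthogonal projection of $\R^H$ onto $R_K(H)^\perp$. A \emph{route} for a pair $f$ is a vector $y_f\in\Z^H$ with $a(y_f)=a_f$. If routes have been chosen for all pairs of a set $J$, its \emph{load} $\nu(J)$ is the operator norm of the map $z\mapsto\sum_{f\in J}z_fPy_f$. A \emph{test vector} is a vector $\theta$, indexed by the routed pairs, of the form $\theta_f=\langle h,Py_f\rangle$ with $|h|\le1$. Thus $\nu(J)$ is the maximum of $|\theta|_J$ over test vectors, and $\nu(J\cup J')^2\le\nu(J)^2+\nu(J')^2$.

The routes $y_f=\one_f$ give $\nu(H)\le1$. Our goal is to route a long pair $e$ with $|Py_e|\le K$. The next lemma says that routes of small load obey all fine relations.

\begin{lemma}\label{lem:transport}
If $\lambda\nu(J)\le K$, then $\sum_fz_fPy_f=0$ for every $z\in R_\lambda(J)$. Equivalently, the restriction of every test vector to $J$ is orthogonal to $R_\lambda(J)$.
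\end{lemma}

\begin{proof}
Let $R_1\subseteq\Lambda(H)$ be the image of $R_\lambda(J)$ under $z\mapsto\sum z_fy_f$. As $P$ is rational, $PR_1$ is a lattice, and it is $K$-fine by Lemma~\ref{lem:fine}(a). By part (b), $R_1+R_K(H)$ is $K$-fine. Maximality gives $R_1\subseteq R_K(H)$.
\end{proof}

\subsection{Single Step}

We now show that three sides of a blown-up $4$-cycle simulate the fourth, in many disjoint places at once. For families of sets indexed by $i$, we write $A=\bigcup_iA_i$ and $A\times Y=\bigcup_i(A_i\times Y_i)$, and similarly for other letters.

\begin{lemma}\label{lem:step}
Let $0<\eta\le1/2$. Let $A_i,X_i,Y_i,Z_i$ be pairwise disjoint sets of ring slots with $|A_i|=\alpha\le\beta=|X_i|$ and $|Y_i|=|Z_i|$. Suppose that $|X_i|,|Y_i|\ge Cr\log^3n/\eta^8$ for a large absolute constant $C$. Put
\[
J_0=(A\times Y)\cup(X\times Y)\cup(X\times Z)\cup B .
\]
With probability at least $1-n^{-10}$ over $\pi$ the following holds. Whenever $J_0$ is routed with load at most $\nu\le K/14$, we can route $A\times Z$ so that every test vector satisfies
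\begin{equation}\label{eq:step}
|\theta|_{A\times Z}\le|\theta|_{A\times Y}+\sqrt{2\alpha/\beta}\;|\theta|_{X\times(Y\cup Z)}+\eta\nu .
\end{equation}
\end{lemma}

The coefficient $1$ on the first term is what lets us take many steps in a row.

\begin{proof}
Let $1/\tau$ be the smallest power of two for which $\gamma=10(\sqrt\tau\ln n)^{1/2}$ satisfies $28\sqrt\gamma\le\eta$. Then $4\le1/\tau=O(\log^2n/\eta^8)$, so $|X_i|,|Y_i|\ge Tr/\tau$.

\smallskip\noindent\emph{An inequality over the reals.}
Order the slots of $A$ and of $Z$ in a fixed way. Fix intervals $A'\subseteq A$ and $Z'\subseteq Z$, with parts $A'_i=A'\cap A_i$ and $Z'_i=Z'\cap Z_i$. Let
\[
J=\big((A'\cup X)\times(Y\cup Z')\big)\cup B .
\]
We claim that with probability $1-O(n^{-18})$, every $\theta\in\R^J$ orthogonal to $R_2(J)$ satisfies
\begin{equation}\label{eq:real}
|\theta|_{A'\times Z'}\le|\theta|_{A'\times Y}+\sqrt{2\alpha/\beta}\;|\theta|_{X\times(Y\cup Z')}+4\sqrt\gamma\,|\theta|_J .
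\end{equation}
Condition on the placement of $B$ and on the \emph{unordered} images of the sets $A'_i\cup X_i$ and $Y_i\cup Z'_i$. This fixes $J$ as a subset of $E$, and so it fixes the projection $\Pi$ of $\R^J$ onto $R_2(J)^\perp$. The images of the $A'_i$ and $Z'_i$ remain independent uniform subsets. By Lemma~\ref{lem:local} we may assume that all pairs of $J\setminus B$ are $\tau$-redundant in $J$, an event determined by the conditioning. Then $\Pi_{ff}\le\tau$ for these pairs.

For a row $u\in A'_i\cup X_i$, let $S_u$ be the restriction to the coordinates $\{u\}\times(Y_i\cup Z'_i)$. Let $\Pi_u$ be the projection on the eigenvectors of $S_u\Pi S_u^\top$ with eigenvalue above $\sqrt\tau$. Since $\sqrt\tau\,\Pi_u\preceq S_u\Pi S_u^\top$, the diagonal entries of $\Pi_u$ are at most $\sqrt\tau$. Split each row of $\theta$ into $\hi_u=\Pi_uS_u\theta$ and $\lo_u=(I-\Pi_u)S_u\theta$.

The matrices $\Pi S_u^\top(I-\Pi_u)S_u\Pi$ have norm at most $\sqrt\tau$, and their sum is at most $I$. Apply Lemma~\ref{lem:sample} to the choice of the rows $A'$, with $p=\alpha/(\alpha+\beta)\le1/2$. After rearranging, it gives
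\[
|\lo|^2_{A'\times(Y\cup Z')}\le(\alpha/\beta)\,|\theta|^2_{X\times(Y\cup Z')}+2\gamma|\theta|_J^2 .
\]
For a fixed row $u$, the matrices $\Pi_u\one_v\one_v^\top\Pi_u$, one for each column $v$, have norm at most $\sqrt\tau$ and sum to $\Pi_u$. Apply Lemma~\ref{lem:sample} to the choice of the columns $Z'$, with $p=1/2$, for every row. Rearranging and summing over $u\in A'$ gives
\[
|\hi|^2_{A'\times Z'}\le|\hi|^2_{A'\times Y}+2\gamma|\theta|_J^2 .
\]
By the triangle inequality,
\[
|\theta|_{A'\times Z'}\le|\theta|_{A'\times Y}+|\lo|_{A'\times Y}+|\lo|_{A'\times Z'}+\sqrt{2\gamma}\,|\theta|_J .
\]
The two middle terms add up to at most $\sqrt2\,|\lo|_{A'\times(Y\cup Z')}$, and \eqref{eq:real} follows.

From now on assume \eqref{eq:real} for all of the at most $n^4$ pairs of intervals. Assume also that each $f=uv\in A_i\times Z_i$ is $\tau$-redundant in $J_0+f$. This follows from Lemma~\ref{lem:local} for the biclique $(X_i+u)\times(Y_i+v)$. These events do not refer to the routes, and together they fail with probability at most $n^{-10}$.

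\smallskip\noindent\emph{Choosing the routes.}
Let $R$ and $z$ witness the redundancy of $f\in A\times Z$ in $J_0+f$, and set $y_f=-\sum_{g\in J_0}z_gy_g$. This is a route for $f$. The lattice $R'=\{z'\in R:z'_f=0\}$ is $4$-fine. Indeed $\det R'\le\det R$ by \eqref{eq:det}, so a sublattice $R''$ of corank $j\ge1$ in $R'$ has $\det R'\le2^{j+1}\det R''\le4^j\det R''$; corank $0$ is trivial.

By Lemma~\ref{lem:transport}, the map $z'\mapsto\sum_gz'_gPy_g$ vanishes on $R'$. It vanishes at $z$ by construction, and hence on $\spn R$. Its norm on $\R^{J_0+f}$ is at most $\nu+|Py_f|$, and $\one_f$ is within distance $1/2$ of $\spn R$. Therefore $|Py_f|\le(\nu+|Py_f|)/2$, that is, $|Py_f|\le\nu$.

\smallskip\noindent\emph{Bounding the load.}
We show that $\nu(A'\times Z')\le3\nu$ for all nonempty intervals, by induction on $|A'|+|Z'|$. If both are singletons, this was just proved. Otherwise split one of them in two. Induction gives the weaker bound $\nu(A'\times Z')\le6\nu$, so $\nu(J)\le7\nu\le K/2$. By Lemma~\ref{lem:transport}, \eqref{eq:real} now applies to every test vector, and its last term is at most $28\sqrt\gamma\,\nu\le\eta\nu$. This improves the bound to $(1+\sqrt2+\eta)\nu\le3\nu$ and completes the induction. In particular \eqref{eq:real} applies with $A'=A$ and $Z'=Z$, which gives \eqref{eq:step}.
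\end{proof}

\subsection{Shortening the Ring}

In this subsection all sizes are powers of two, and the load of a ring means the load of its union with $B$.

\begin{lemma}\label{lem:round}
Consider a ring of type $(b,c,m)$ on ring slots of $H$. Let $2\le L\le m/2$ and $b/L\le b'\le bL/2$, and suppose $b/2,\,c\ge C(4L)^8r\log^3n$. There is a ring of type $(b',c,m/L)$ on a subset of its slots, chosen independently of $a$ and $\pi$, for which the following holds with probability at least $1-L^2n^{-10}$. If the first ring is routed with load at most $\nu$, and
\[
\nu'=9\sqrt{Lb'/b}\;\nu\le K/28,
\]
then the second can be routed with load at most $\nu'$.
\end{lemma}

\begin{proof}
Keep the column layers $Y_{iL}$. Let $\alpha=\min\{b',b/2\}$ and $g=b'/\alpha\le L$, and note that $L\alpha/b\ge1$. Divide each row layer $X_h$ into two halves and call the second one $X_h^\circ$. For $1\le j\le g$, let $A^j_i$ consist of $\alpha$ slots of the first half of $X_{iL+j}$. The new row layer between $Y_{iL}$ and $Y_{iL+L}$ is $\bigcup_jA^j_i$.

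Fix $j$, and for $0\le h\le L$ let $N_h=\bigcup_i(A^j_i\times Y_{iL+h})$. The blocks $N_{j-1}$ and $N_j$ belong to the old ring. For $h=j,\dots,L-1$ in turn, route $N_{h+1}$ from $N_h$ by applying Lemma~\ref{lem:step} to the sets $A^j_i$, $X^\circ_{iL+h+1}$, $Y_{iL+h}$, $Y_{iL+h+1}$, with $\eta=1/(4L)$.

We claim that each of these blocks has load at most $\mu=6\sqrt{L\alpha/b}\,\nu$. If this holds for the earlier blocks, then in every step so far $J_0$ has load at most $2\mu\le K/14$. Add up \eqref{eq:step} over these steps. The middle terms concern disjoint sets of edges of the old ring, so by Cauchy--Schwarz
\[
|\theta|_{N_{h+1}}\le\nu+2\sqrt{\alpha/b}\cdot\sqrt L\,\nu+L\eta\cdot2\mu\le\mu .
\]
In the same way we move left from $N_{j-1}$ to $N_0$. The new ring is the union over $j$ of the blocks $N_0$ and $N_L$, so its load is at most $\sqrt{2g\mu^2+\nu^2}\le\nu'$. We used at most $L^2$ steps.
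\end{proof}

\begin{lemma}\label{lem:route}
There is a pair $e$ of ring slots, depending only on the parameters, whose layers are at distance at least $q^2$ and which, with probability at least $1-n^{-5}$, has a route with $|Py_e|\le K$.
\end{lemma}

\begin{proof}
Say that a ring of type $(t_1w_0,t_1w_0,2q_1^2)$ has \emph{shape} $(t_1,q_1)$. We start with shape $(t,q)$ and load at most $1$, and maintain $1\le t_1\le q_1$. While $q_1>1$, let $L$ be the largest power of two not above $\min\{q_1,4t_1^{1/9}\}$, and put
\[
q_2=q_1/L,\qquad t_2=\min\{t_1L/2,\;q_2\}.
\]
Then $t_1/L\le t_2\le t_1L/2$. Apply Lemma~\ref{lem:round} with $b'=t_2w_0$, exchange the roles of rows and columns, and apply it again. The size conditions hold because $L^9\le4^9t_1$ and $C_0$ is large. This round produces shape $(t_2,q_2)$ and multiplies the bound on the load by
\[
81\,\frac{Lt_2}{t_1}=81\,\frac{q_1/t_1}{q_2/t_2}.
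\]

There are $O(\log\log n)$ rounds. Indeed $L\ge\max\{4,2t_1^{1/9}\}$ except in the last round. So $t_2\ge\max\{2t_1,t_1^{10/9}\}$ until the two parameters meet. After that they stay equal, and $q_2\le q_1^{8/9}/2$. The final shape is $(1,1)$, and the product of the factors is $81^{O(\log\log n)}q/t$. This is at most $K/28$ for large $C_1$. The bounds on the load only increase, so every use of Lemma~\ref{lem:round} is justified. As $L^2\le q^2\le n$, the total failure probability is at most $n^{-5}$.

All choices of slots can be made invariant under the half-turn of the original ring, which then acts as the half-turn of each later ring. The final ring has four layers, so it is a biclique, and it contains two antipodal slots $v,v'$ on the same side. Their layers in the original ring are at distance $\ell=2q^2$. Let $u$ be a slot on the other side. Take for $e$ whichever of $uv,uv'$ is longer.
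\end{proof}

\subsection{From a Route to Noise}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Fix $\pi$ for which Lemma~\ref{lem:route} gives a route $y=y_e$, and let $R=R_K(H)$. Removing the restriction $|\zeta_f|\le U$ changes the law of $\zeta$ by less than $1/n$, so we remove it.

We use the standard smoothing argument \cite{MR}. Theorem~\ref{thm:rm} applies to $KR^*$ with $b=O(\log n)$. Since $\sigma/(Kb)=\Omega(\log n)$,
\[
\epsilon:=\sum_{\theta\in R^*\setminus\{0\}}e^{-\pi\sigma^2|\theta|^2}\le2^{-(\sigma/(Kb))^2}\le1/n .
\]
By Poisson summation, $\Prob[\zeta\in z+R]=(1\pm\epsilon)\,c\,e^{-\pi|Pz|^2/\sigma^2}$ for all $z\in\Z^H$, where $c$ does not depend on $z$. As $\E\zeta=0$, the Kullback--Leibler divergence between $\zeta$ and $\zeta+y$ modulo $R$ is at most
\[
\frac{\pi}{\sigma^2}\,\E\big(|P(\zeta-y)|^2-|P\zeta|^2\big)+O(\epsilon)=\frac{\pi|Py|^2}{\sigma^2}+O(\epsilon)=O(\log^{-4}n).
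\]
The sketch vanishes on $R$ and maps $y$ to $a_e$. Pinsker's inequality now gives the claimed bound for the sketch after erasure.

The original sketch of $\zeta$ differs from this one by an independent summand, coming from the erased pairs, and such a summand cannot increase the distance. The value $a_e$ is the same for both sketches unless $\pi$ places $e$ on an erased pair, which has probability $O\big(\frac{s\log^3n}{nr}\big)$.
\end{proof}

\section{Proof of Theorem \ref{thm:bits}}

Now $t=q$, so $U$ is a fixed power of $\log n$. Let $T'$ be the smallest power of two not below $U^2\log^2n$. We show that a random bit on every edge hides as much as the noise $\zeta$ on a $1/(16U^2)$ fraction of the edges.

Let $\xi$ be a uniform bit. For an observation $O$ in $\G$, put $V(O)=\E\,\mathrm{Var}(\xi\mid O)$. Adding independent noise to $O$ cannot decrease $V$. If $\mu_0,\mu_1$ are the laws of $O$ given $\xi=0,1$, then $\frac14-V(O)=\frac18\sum(\mu_0-\mu_1)^2/(\mu_0+\mu_1)$, and therefore
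\begin{equation}\label{eq:tv}
\TV(\mu_0,\mu_1)^2\le1-4V(O)\le\TV(\mu_0,\mu_1).
\end{equation}
Call a random element of $\G$ \emph{smooth along $g$} if it is distributed as $N+bg$, where $b$ given $(N,k)$ is binomial with parameters $k$ and $1/2$, and $k$ is a random integer with $\Prob[k<T'/8]\le n^{-10}$.

\begin{lemma}\label{lem:exchange}
Suppose that $O$ is the sum of an element smooth along $g$ and an element that, jointly with $\xi$, is independent of it. Let $\omega_0$ be a uniform bit and $\zeta_0$ an integer variable in $[-U,U]$, both independent of $(\xi,O)$. With $p=1/(16U^2)$,
\[
p\,V(O+\zeta_0g)+(1-p)V(O)\le V(O+\omega_0g)+n^{-10}.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $O$. Put $m(o)=\E[\xi\mid O=o]$, taking $m=1/2$ off the support, and $d(o)=m(o+g)-m(o)$. Let
\[
\mathcal D=\sum_o\min\{\mu(o),\mu(o+g)\}\,d(o)^2 .
\]
Computing the conditional variance of $m(O)$ given $O+\omega_0g$ shows
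\[
V(O+\omega_0g)-V(O)=\frac12\sum_o\frac{\mu(o)\mu(o+g)}{\mu(o)+\mu(o+g)}\,d(o)^2\ge\frac{\mathcal D}4 .
\]
Conditional expectation is the best predictor, so by Cauchy--Schwarz
\[
V(O+\zeta_0g)-V(O)\le\E\big(m(O)-m(O+\zeta_0g)\big)^2\le U\sum_{j=-U}^{U-1}\E\,d(O+jg)^2 .
\]
For $k\ge T'/8$, all but $n^{-10}$ of the binomial mass lies within $\sqrt k\log^{2/3}n$ of $k/2$. There, a shift by at most $U+1$ changes the probability by a factor $\exp(O(\log^{-1/3}n))\le2$. Since $\mu$ is a mixture of images of binomial laws, we get $\mu(o-jg)\le2\min\{\mu(o),\mu(o+g)\}$ up to an error of total mass $2n^{-10}$. Thus each term of the last sum is at most $2\mathcal D+2n^{-10}$, and $p\,(V(O+\zeta_0g)-V(O))\le\mathcal D/4+n^{-10}$.
\end{proof}

We reserve half of the bits to supply the smoothness. Color each pair of $E$ red or blue, uniformly and independently of everything else.

\begin{lemma}\label{lem:smooth}
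There is a set of \emph{rough} pairs, depending only on $a$ and the parameters and forming an $o(1)$ fraction of $E$, such that the following holds with probability $1-o(1)$ over $\pi$ and the colors. For every $g\in H$ that is not rough, the sum of $\omega_fa_f$ over the red $f\in H-g$ is smooth along $a_g$.
\end{lemma}

\begin{proof}
Let $F'$ consist of $n_0/r$ disjoint copies of $K_{r/T',\,r/T'}$, placed uniformly and carrying independent uniform bits $\omega_f$. For $g\in F'$, let $N_g$ be the sum of $\omega_fa_f$ over the red $f\in F'-g$. Fix the placement and the colors. The bits are independent, so their mutual informations with the whole red sum add up to at most its entropy, which is at most $s$. By symmetry, for each $g$,
\[
\E\,I(\omega_g;\,N_g+\omega_ga_g)\le\frac{2s}{|F'|}=\frac{2sT'^2}{n_0r}=o(1)
\]
when $C_2$ is large. By Pinsker's inequality this mutual information is at least $\frac12\TV(N_g,N_g+a_g)^2$. Call the colored copy of $F'$ \emph{good for $g$} if this distance is at most $1/2$. Call $f\in E$ rough if, given that $g$ is placed on $f$, the copy fails to be good with probability above $2^{-8}$. By Markov's inequality, an $o(1)$ fraction of the pairs are rough.

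Every edge $g$ of $H$ lies in a copy of $F_r$ inside $H$. Hence it lies in $T'$ copies of $F'$ that share only the ends of $g$. Condition on a placement of $g$ that is not rough. The colors of the other edges are independent across the copies. So Lemma~\ref{lem:perm} bounds the probability that some $T'/2$ copies fail by $2^{T'}(2^{-8})^{T'/4}=2^{-T'}$. With probability $1-o(1)$, every such $g$ has at least $T'/2$ good copies.

Let $\mu$ be the law of $N_g$ in a good copy, and let $\mu'(o)=\min\{\mu(o),\mu(o+a_g)\}$. Then $\mu'$ has mass at least $1/2$, and $\frac12\mu'(o)+\frac12\mu'(o-a_g)\le\mu(o)$. So $N_g$ can be sampled by a procedure that, with probability at least $1/2$, ends by adding $a_g$ times a fresh uniform bit. By a Chernoff bound, at least $T'/8$ copies do so, except with probability $n^{-10}$. Their fresh bits form the required binomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bits}]
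Fix $\pi$ and the colors as in Lemma~\ref{lem:smooth}, and start from $O=\xi a_e+a(\omega)$. Let $S\subseteq E$ contain each blue pair that is not rough independently with probability $p$. Go through the blue edges $g$ of $H$ that are not rough. Replace the term $\omega_ga_g$ by $\zeta_ga_g$ if $g\in S$, and by $0$ otherwise. The red terms are untouched, so Lemma~\ref{lem:exchange} applies each time. It shows that the average of $V$ over $S$ grows by at most $n^{-10}$. Then drop all remaining bits, which cannot increase $V$. Averaging over everything,
\[
\E\,V\big(\xi a_e+a(\omega)\big)\ge\E\,V\big(\xi a_e+a^S(\zeta)\big)-o(1),
\]
where $a^S$ is the sketch $a$ with all pairs outside $S$ erased.

The set $S$ is independent of $\pi$, so Theorem~\ref{thm:gauss} applies to $a^S$. Let $\mathcal F$ be the event that $\TV(a^S(\zeta),a^S(\zeta)+a_e)$ exceeds the bound of that theorem. When $e\in S$ we have $a^S_e=a_e$, so $\Prob[\mathcal F\wedge e\in S]\le O\big(\frac{s\log^3n}{nr}\big)+n^{-5}$. Given $\pi$, the event $\mathcal F$ depends only on $S\cap H$, and $e\notin H$. Therefore
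\[
\Prob[\mathcal F]\le\Prob[e\text{ is rough}]+\frac2p\,\Prob[\mathcal F\wedge e\in S]=o(1)
\]
for large $C_2$. Two applications of \eqref{eq:tv} finish the proof.
\end{proof}

\section{Space Lower Bounds}

We first pass from algorithms to sketches. Reductions of this kind go back to \cite{LNW,AHLW}. Fourier-analytic ones for streams of polynomial length appear in \cite{HLY,JLY}, and the use of dissociated frequencies is due to Chang \cite{Chang}. We include a proof of the form that we need.

\begin{lemma}\label{lem:lift}
Let $(x,e,\xi)$ be a random graph with entries at most $n^2$, a query and a bit. Suppose that an algorithm with $s\in[\log n,n^2]$ bits, given any dynamic stream for $x$ and then $e$, outputs $\xi$ with probability at least $2/3$. Then there is a sketch $a$ of size $O(s\log n)$ such that $\xi$ can be guessed from $a(x)$ and $e$ with probability at least $0.6$.
\end{lemma}

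\begin{proof}
Let $k=n^{10}$. Let $x^1,\dots,x^k\in\Z^E$ have independent binomial coordinates with parameters $n^{25}$ and $1/2$, and let $S$ be their sum. The stream inserts $x^1,\dots,x^k$ in turn. It then moves each coordinate monotonically from $S_f$ to $x_f$. This is a dynamic stream, and its last part depends only on $x-S$.

Condition on the random string and on the states after the $k$ insertions. The $x^i$ stay independent, each conditioned on one event. With probability at least $0.99$, all these events have probability at least $\delta=2^{-s}/(100k)$. Fix such an outcome for which the success probability is at least $0.65$. The answer is now a function of $x-S$ and $e$.

Let $\phi_i$ be the characteristic function of the conditioned $x^i$ on the torus $(\R/\Z)^E$, and let $\psi=\frac1k\sum_i|\phi_i|^2$. The function $\sqrt{1-\psi(\theta)}$ is subadditive, being the $L^2$ norm of $\sqrt2\sin\pi\langle\theta,x^i-\tilde x^i\rangle$ for a uniform $i$ and an independent copy $\tilde x^i$. Let $\Gamma$ be the set where it is at most $n^{-3}$. Outside $\Gamma$, the law $\mu$ of $S$ has $|\hat\mu|^2\le\psi^k\le e^{-n^4}$.

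Put $\Delta=n^{-11}$. Suppose $m$ frequencies have $\psi\ge1/2$ and are pairwise $\Delta$-separated in $\ell_\infty$. For some $i$, the values $|\phi_i|^2$ at these frequencies add up to at least $m/2$. Under the unconditioned binomial law their characters have pairwise inner products at most $(\cos\pi\Delta)^{n^{25}}\le e^{-n^3}$ in modulus. The conditioned density has squared norm at most $1/\delta$. Hence $m/2\le(1+me^{-n^3})/\delta$, which gives $m\le4/\delta$.

Take a maximal sequence $\theta_1,\dots,\theta_h\in\Gamma$ whose $2^h$ subset sums are pairwise $\Delta$-separated. Sums of at most $n^3/2$ elements of $\Gamma$ have $\psi\ge1/2$. So the previous bound, applied to prefixes, gives $h=O(s)$. By maximality, every $\theta\in\Gamma$ is within $\Delta$ of a combination of the $\theta_j$ with coefficients in $\{-1,0,1\}$. Round each $\theta_j$ to a vector $\theta_j'$ of multiples of $n^{-14}$, and define
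\[
a(x)=\big(\langle\theta'_j,x\rangle\bmod1\big)_{j\le h}.
\]
This sketch has size $O(s\log n)$.

Let $a(y)=0$ and $\|y\|_\infty\le n^2$. For $\theta\in\Gamma$, the number $\langle\theta,y\rangle$ is within $2\Delta\|y\|_1\le n^{-7}$ of an integer. Let $\partial$ be translation by $y$ minus the identity, and let $j=n^3$. The Fourier transform of $\partial^j\mu$ is at most $(7n^{-7})^j$ in modulus, both on and off $\Gamma$. Its support has at most $2^j$ points. So $\|\partial^j\mu\|_1\le\gamma^j$ with $\gamma=14n^{-7}$.

Consider $G(u)=\langle\mathrm{sign}(\partial\mu),e^{u\partial}\mu\rangle$ for $u\ge0$. The operator $e^{u\partial}$ is an average of translations, so $|G|\le1$ and $|G^{(j)}|\le\gamma^j$. The Taylor polynomial of $G$ of degree $j-1$ is therefore bounded by $2$ on $[0,1/\gamma]$. Markov's inequality for polynomials gives
\[
\|\partial\mu\|_1=G'(0)\le4j^2\gamma=O(1/n).
\]
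Given $a(x)$, pick any $x'$ with entries in $[0,n^2]$ and $a(x')=a(x)$, sample $S$, and answer according to $x'-S$. The laws of $x'-S$ and $x-S$ are $O(1/n)$ apart, so this succeeds with probability at least $0.6$.
\end{proof}

Both problems below need $\Omega(n)$ bits by the usual reduction from indexing: stream a subgraph of a star and query one of its pairs. We may therefore assume $s=\Omega(n)$.

\begin{theorem}\label{thm:dist}
Let $D,M\ge1$. Suppose that a one-pass algorithm $D$-approximates the distance of the query pair with probability at least $2/3$, on every dynamic stream whose final multiplicities are at most $M$. Then it uses
\[
\tOm\Big(\min\{M,\sqrt D\}\cdot\frac{n^2}{D^{3/2}}\Big)
\]
bits. The same bound holds for the size of a randomized sketch that works on all graphs with multiplicities at most $M$.
\end{theorem}

\begin{proof}
Let $s\ge n$ be an upper bound on the size of the sketch, either the given one or the one from Lemma~\ref{lem:lift}. Let $r$ be the smallest power of two not below $(s/n)\log^{C_2}n$, so $w_0=\tO(s/n)$. Let $q$ be the smallest power of two with $q^2>D$. We will add $\xi\one_e$ to a random graph supported on $H$. The ends of $e$ are then at distance $1$ if $\xi=1$, and at distance at least $q^2>D$ if $\xi=0$. So $\xi$ can be guessed with probability $0.6$ from $\pi$ and one fixed sketch of the graph.

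For $M=1$ take $t=q$ and $x=\omega+\xi\one_e$. Theorem~\ref{thm:bits} rules out such a guess, so \eqref{eq:fit} must fail. That is, $2tq^2w_0>n_0$, and $s=\tOm(n^2/(tq^2))=\tOm(n^2/D^{3/2})$.

For general $M$, let $t\le q$ be the smallest power of two for which $2U\le M$. If there is none, then $M=\tO(1)$ and the previous case suffices. Otherwise $t=\tO(1+q/M)$. Take $x=\zeta+U\one_H+\xi\one_e$, where $\one_H$ is the indicator of $H$. Its entries lie in $[0,2U]$, and $2U\le n$ under \eqref{eq:fit}. The shift by $a(U\one_H)$ is known from $\pi$, so Theorem~\ref{thm:gauss} rules out the guess. Again $s=\tOm(n^2/(tq^2))$, which is the stated bound.
\end{proof}

The bound applies to any algorithm that outputs a spanner. It also holds for the distance between two vertices fixed in advance: add two new vertices and join them to the query pair at the end of the stream.

For $M=1$ and $D\le n^{2/3}$ it is matched by the linear sketch of \cite{FKN}. For $M\ge\sqrt D$ it is matched by the following simple algorithm, in the spirit of \cite{KW}. For a parameter $d$, use sparse recovery and $\ell_0$-sampling to obtain all edges at the vertices with at most $d$ neighbors, and $d$ distinct neighbors of every other, \emph{heavy}, vertex. Subtract the former edges from the sketch of \cite{AGM1} to obtain a spanning forest of the heavy vertices. This takes $\tO(nd)$ bits. A maximal set of heavy vertices with disjoint stored neighborhoods has at most $n/d$ members, and every heavy vertex is within distance $2$ of one of them. So the stored edges form a spanner of stretch $5n/d$, and we take $d=\lceil5n/D\rceil$.

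\begin{theorem}\label{thm:spectral}
Let $\kappa\ge1$. Suppose that a one-pass algorithm $\kappa$-approximates the effective resistance of the query pair with probability at least $2/3$, on every dynamic stream whose final weights are at most $n$. Then it uses $\tOm(n^{6/5}/\kappa^{2/5})$ bits. In particular this holds for any algorithm that outputs a matrix $\hat L$ with $L\preceq\hat L\preceq\kappa L$, where $L$ is the Laplacian.
\end{theorem}

\begin{proof}
Choose $s$ and $r$ as before and take $t=1$, so that $w=\tO(s/n)$ and $U=\tO(q)$. Let $x=\zeta+U\one_H+\xi\one_e$. If $\xi=1$, the resistance across $e$ is at most $1$. If $\xi=0$, give each ring slot a potential equal to the distance of its layer from the layer of one end of $e$. The ring has $4q^2w^2$ edges of weight at most $2U$, so this potential has energy at most $8q^2w^2U$. It differs by at least $q^2$ across $e$. The resistance is therefore at least $q^2/(8w^2U)$.

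Choose $q=\tO(\kappa w^2)$ so that this exceeds $\kappa$. If \eqref{eq:fit} holds, then the weights are at most $n$ and the algorithm determines $\xi$. This contradicts Lemma~\ref{lem:lift} and Theorem~\ref{thm:gauss}. Hence $2q^2w>n_0$, which gives $\kappa^2(s/n)^5=\tOm(n)$.
\end{proof}

\section{Conclusion and Open Problems}

Up to polylogarithmic factors, stretch $D$ in one pass over a dynamic stream costs $n+n^2/D^{3/2}$ bits for simple graphs and $n+n^2/D$ bits for multigraphs. A constant-factor spectral sparsifier of a weighted graph needs $n^{6/5}$ bits, matching the number of measurements in the best known sketch. So cut sparsification stays within semi-streaming space under arbitrary updates, while distances and the weighted spectrum do not.

Three questions remain. First, Lemma~\ref{lem:lift} uses parallel edges at intermediate times, and some such freedom is needed for a general reduction to sketches \cite{KP}. If the graph must be simple at every moment, we have proved the bound $\tOm(n^2/D^{3/2})$ only for linear sketches. We expect it to hold for all algorithms. Second, we do not know whether Theorem~\ref{thm:dist} is tight for $1\ll M\ll\sqrt D$, or Theorem~\ref{thm:spectral} for polynomially large $\kappa$. Third, it would be interesting to know whether effective resistance limits what a small sketch can detect in graphs other than rings.

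\end{document}
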